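# Ordinary lines in modular Jacobians: weight one forms modulo 2 and multiplicity two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible representation $G_{\mathbb Q}\to \mathrm{GL}_2(\overline{\mathbb F}_2)$ unramified at 2 comes from a Katz cusp form of weight one. This was the remaining case of Edixhoven's refinement of Serre's conjecture. We also determine the multiplicity of every ordinary non-Eisenstein maximal ideal in the Jacobians $J_H(M)$, for all levels and residue characteristics. It is two if the local Galois representation is scalar, and one otherwise. This answers a question of Kilford and Wiese, which was open in characteristic 2.

## 1. Introduction

### Two problems

**Weight one.** Serre's modularity conjecture is a theorem of Khare, Wintenberger and Kisin [KhW]. Edixhoven's refinement [Ed] also predicts that an odd irreducible $\bar\rho:G_{\mathbb Q}\to\mathrm{GL}_2(\overline{\mathbb F}_p)$ unramified at $p$ comes from a Katz form of weight one. This was known in three cases:

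- $\bar\rho(\mathrm{Frob}_p)$ has distinct eigenvalues (Gross [Gr]);
- $p$ is odd (Coleman–Voloch [CV]);
- $\bar\rho$ is dihedral (Wiese [W1]).

The case of $p=2$ and a repeated eigenvalue remained open; see [W2, §1].

**Multiplicity.** Let $J$ be a modular Jacobian with Hecke algebra $\mathbb T$. Let $\mathfrak m\subset\mathbb T$ be a maximal ideal of residue characteristic $p$ with $\bar\rho_{\mathfrak m}$ absolutely irreducible. The problem of computing
$$\mu(\mathfrak m)=\tfrac12\dim_{\mathbb T/\mathfrak m}J[\mathfrak m]$$
goes back to Mazur [Ma]. Work of Mazur, Ribet, Gross, Edixhoven and Buzzard gives $\mu=1$ for representations of weight $2\le k\le p$, unless $\bar\rho_{\mathfrak m}$ is unramified at $p$ with scalar Frobenius (see [KiW, Theorem 1.2]). In that scalar case the following was known.

- Kilford [Ki] found examples with $\mu>1$, for $p=2$.
- Wiese [W2] proved $\mu>1$. For $p=2$ he had to assume that the weight one form exists.
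- Kilford and Wiese [KiW, Question 1.9], and also Buzzard and Parson, asked whether $\mu$ always equals 2.
- Calegari and Geraghty [CG, Theorem 4.8] proved $\mu=2$ for odd $p$ at minimal level, by patching.

### Results

**Theorem A.** *Let $\bar\rho:G_{\mathbb Q}\to\mathrm{GL}_2(\overline{\mathbb F}_2)$ be continuous, irreducible and unramified at 2, of conductor $N$. Then $\bar\rho$ comes from a Katz cuspidal eigenform of weight one on $\Gamma_1(N)$ over $\overline{\mathbb F}_2$.*

Now let $p$ be any prime, $M\ge1$ any integer and $H\subset(\mathbb Z/M)^\times$ any subgroup. Put $J=J_H(M)$; this includes $J_0(M)$ and $J_1(M)$. We write $T_\ell$ also for $U_\ell$ when $\ell\mid M$, and call $\mathfrak m$ *ordinary* if $T_p\notin\mathfrak m$.

Let $\mathbb T'\subset\mathbb T$ be generated by the diamond operators and the $T_\ell$ with $\ell\ne p$. Put $\mathfrak n=\mathfrak m\cap\mathbb T'$ and $k=\mathbb T'/\mathfrak n$. Let $V$ be the model of $\bar\rho_{\mathfrak m}$ over $k$. A superscript "ord" denotes the summand on which $T_p$ is invertible. Let $G_p\supset I_p$ be the decomposition and inertia groups at $p$. The group $G_p$ acts on $\overline{\mathbb F}_p$ in the natural way.

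**Theorem B.** *Suppose $\mathfrak m$ is ordinary and $V$ is absolutely irreducible. There is a natural isomorphism*
$$\Phi:\operatorname{Hom}_{k[G_{\mathbb Q}]}\big(V,J[\mathfrak n]^{\rm ord}\big)\xrightarrow{\ \sim\ }\operatorname{Hom}_{\mathbb F_p[G_p]}\big(V,\overline{\mathbb F}_p\big)$$
*taking $T_p$ to precomposition with $\mathrm{Frob}_p$. Consequently:*

1. *$J[\mathfrak n]^{\rm ord}\cong V^2$ if $V$ is unramified at $p$, and $J[\mathfrak n]^{\rm ord}\cong V$ otherwise.*
2. *$\mu(\mathfrak m)=2$ if $V$ is unramified at $p$ with scalar Frobenius, and $\mu(\mathfrak m)=1$ otherwise.*
3. *In the scalar case, sending a copy of $V$ in $J[\mathfrak m]$ to its ordinary line (defined in §6) is a bijection onto the set of all $k$-lines in $V$.*

Part 2 answers the Kilford–Wiese question for every $p$. By [KiW, Corollary 1.6], the Gorenstein defect in their question is therefore always 2. Part 2 goes beyond [CG] by allowing $p=2$ and arbitrary level. For $p=2$ and odd level, part 1 is the statement left open at the end of [W2, §4].

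**Theorem C.** *Let $J=J_0(N)$, and let $\mathfrak m$ have residue characteristic $p$, with $p^2\nmid N$ and $\bar\rho_{\mathfrak m}$ absolutely irreducible. Then $\mu(\mathfrak m)=1$, except in the following two cases, where $\mu(\mathfrak m)=2$:*

- *$p=2$, $T_2\notin\mathfrak m$, and $\bar\rho_{\mathfrak m}|_{G_2}$ is trivial;*
- *$p=2$, $T_2\in\mathfrak m$, and $\bar\rho_{\mathfrak m}$ is unramified at 2 (this forces $2\mid N$).*

In particular, all non-Eisenstein multiplicities in $J_0(N)$ are determined for squarefree $N$.

### Method and credit

The guiding idea comes from Betina and Dimitrov [BD]. At a $p$-irregular weight one point the local representation is scalar, so it singles out no line. Each Hida family through their point nevertheless selects a line in the global representation. They show, under a non-vanishing hypothesis, that these lines distinguish the families. They read off the generalized eigenspace from the duality between Hecke algebras and $q$-expansions. We carry this picture to characteristic $p$, with copies of $V$ in a Jacobian in place of Hida families.

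To show that the lines distinguish the copies, we use the unbounded denominators theorem [CDT] and the contraction property of Coleman's norm operator [Co]. The former was applied to roots of modular functions by Yin, and to the Manin constant by Chi, Liu and Nie (see [CLN]). Najman, Nie, Wei, Zhu and Zou [NNWZZ] applied it to rational torsion, and our series $\kappa(x)$ is essentially their "pattern".

Theorem A uses the reduction modulo 2 of the operator $\frac1p\log\big(G^p/G^\sigma(q^p)\big)$ of Dwork and Coleman. We observe that it turns unramified 2-torsion points into weight one forms. The passage from weight one forms to higher multiplicity follows Wiese's doubling idea [W2].

## 2. Conventions and quoted results

Fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and $\overline{\mathbb Q}_p$. Frobenius elements are arithmetic. We use the model of $X=X_H(M)$ in which $G_{\mathbb Q}$ acts on functions through their $q$-expansion coefficients at $\infty$.

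Hecke operators act on functions, divisors and $J=\operatorname{Pic}^0X$ by the same coset representatives as on differentials. For a nonzero function $G$ this gives
$$T_\ell G=\mathcal N_\ell(G)\cdot(\langle\ell\rangle G)(q^\ell),\qquad \mathcal N_\ell(G)(q^\ell)=\prod_{\zeta^\ell=1}G(\zeta q),\tag{1}$$
where the factor $(\langle\ell\rangle G)(q^\ell)$ is omitted if $\ell\mid M$. These operators are defined over $\mathbb Q$. For $\ell\nmid Mp$, the Eichler–Shimura relation $\mathrm{Frob}_\ell^2-T_\ell\mathrm{Frob}_\ell+\ell\langle\ell\rangle=0$ holds on $J[p]$.

Put $\Delta=\operatorname{Gal}(X_1(M)/X)$ and $\Sigma=\ker(J[p]\to J_1(M)[p])$. Kummer theory embeds $\Sigma$ in $\operatorname{Hom}(\Delta,\mu_p)$. So $G_{\mathbb Q}$ acts on $\Sigma$ by the cyclotomic character.

Throughout, $V$ is absolutely irreducible. We use the following known results.

**(F1) Duality** [DI, §12]. The $T_n$ span $\mathbb T$. The map $\phi\mapsto\sum\phi(T_n)q^n$ identifies $\operatorname{Hom}(\mathbb T,\mathbb Z)$ with the weight two cusp forms having integer coefficients. The module $H_1(X,\mathbb Q)$ is free of rank two over $\mathbb T\otimes\mathbb Q$.

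For $X=X_1(M)$ we write $\mathcal S(M)=\operatorname{Hom}(\mathbb T,\overline{\mathbb F}_p)\subset\overline{\mathbb F}_p[[q]]$.

**(F2) Boston–Lenstra–Ribet** [BLR]. A $k[G_{\mathbb Q}]$-module on which each group element satisfies its characteristic polynomial on $V$ is a direct sum of copies of $V$. By Eichler–Shimura and Chebotarev, this applies to every $\mathbb T'[G_{\mathbb Q}]$-subquotient of $J[p]$ killed by $\mathfrak n$.

**(F3) Ihara's lemma** [Ri, §4]. Suppose $p\nmid M$, and let $J'$ be the Jacobian for $\Gamma_1(M)\cap\Gamma_0(p)$. Let $B_1,B_p$ be the pullbacks along $\tau\mapsto\tau$ and $\tau\mapsto p\tau$. Then $(B_1,B_p):J_1(M)^2\to J'$ is injective.

**(F4) Unbounded denominators** [CDT, Theorem 1.0.1 and Remark 6.3.1]. Let $f$ be a modular form for a finite index subgroup of $\mathrm{SL}_2(\mathbb Z)$, holomorphic on the upper half plane and meromorphic at the cusps. If $f\in\mathcal O_F[[q]]$ for a number field $F$, then $f$ is modular for a congruence subgroup.

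**(F5) Modularity.** Let $\bar\rho$ be odd, irreducible and unramified at $p$, of conductor $N$. If $p=2$, it comes from a weight two newform of level $N$ [KhW, Theorem 1.2]. If $p$ is odd, it comes from a Katz cuspidal eigenform of weight one and level $N$ ([KhW], [Ed, Theorem 4.5], [CV]).

**(F6) The non-ordinary case** [Ed, Theorems 2.6 and 9.2]. If $p\nmid M$ and $T_p\in\mathfrak m$, then $I_p$ acts on $V$ through the fundamental characters of level two, and $\mu(\mathfrak m)=1$. In particular $V_{I_p}=0$. The multiplicity statement passes from $J_1(M)$ to $J$ because $J[\mathfrak m]\cap\Sigma=0$.

**(F7) Katz forms** ([Ka], [Gr, §4]). Let $N\ge5$ be prime to $p$. Let $M_w\supset S_w$ be the Katz forms and cusp forms of weight $w$ on $\Gamma_1(N)$ over $\overline{\mathbb F}_p$.

- The Hasse invariant $A\in M_{p-1}$ has $q$-expansion 1. It has simple zeros at the supersingular points.
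- The operator $\theta=q\,d/dq$ maps $M_w$ to $M_{w+p+1}$. It commutes with diamond operators and satisfies $T_\ell\theta=\ell\theta T_\ell$ for $\ell\neq p$. Its kernel consists of the forms $A^rg^p$.
- The operator $T_p$ acts on $M_1$ and $S_1$, commuting with the other Hecke operators. For $g\in S_1$, both $g(q)$ and $g(q^p)$ are $q$-expansions of elements of $S_p$. On $S_p$, $T_p$ acts as $U:\sum a_nq^n\mapsto\sum a_{pn}q^n$, and
$$U\big(g(q^p)\big)=g,\qquad Ug=T_pg-(\langle p\rangle g)(q^p).\tag{2}$$
- Put $N^*=N$ if $p=2$, and $N^*=Np$ otherwise. Then $S_p\subset\mathcal S(N^*)$, compatibly with all $T_n$. For odd $p$ this is due to Serre; see [KiW, Proposition 2.3].

## 3. The power series of a torsion point

A point $x\in J[p]$ is the class of a divisor $D$ with $pD=\operatorname{div}G$. We say that $G$ *represents* $x$. This identifies $J[p]$ with the classes in $\overline{\mathbb Q}(X)^\times/\overline{\mathbb Q}(X)^{\times p}$ whose divisor is divisible by $p$.

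**Lemma 1.** *Let $G\in F(X)$ represent $x$, where $F$ is a number field. Let $E$ be the completion of $F$ at any finite place, with ring of integers $\mathcal O$. Then*
$$G=c\,h^pu,\qquad c\in E^\times,\quad h\in\operatorname{Frac}\mathcal O[[q]],\quad u\in1+q\mathcal O[[q]].$$

*Proof.* Let $\varpi$ be a uniformizer. The functions on $X_F$ regular away from the cusps form a Dedekind ring, and their $q$-expansions have bounded denominators. So this ring maps to $\mathcal O[[q]][1/q\varpi]$. By Weierstrass preparation, the latter is a principal ideal domain with unit group $E^\times q^{\mathbb Z}(1+q\mathcal O[[q]])$.

The fractional ideal of $G$ is a $p$-th power, so $G=cq^ah^pu$. Since $p\mid\operatorname{ord}_\infty G$, we have $p\mid a$. Absorb $q^a$ into $h^p$. ∎

Let $\mathcal U$ be the union of the groups $1+q\mathcal O_E[[q]]$, and $\mathcal K$ the union of the fields $\operatorname{Frac}\mathcal O_E[[q]]$, over the finite extensions $E/\mathbb Q_p$ in $\overline{\mathbb Q}_p$. Since $\mathcal O_E[[q]]$ is normal, $\mathcal U/\mathcal U^p$ injects into $\mathcal K^\times/\mathcal K^{\times p}$.

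Lemma 1, at our fixed place above $p$, therefore defines homomorphisms on $J[p]$:
$$\kappa(x)=[u]\in\mathcal U/\mathcal U^p,\qquad \delta(x)=\theta\bar u/\bar u\in q\overline{\mathbb F}_p[[q]],\qquad\lambda(x)=a_1(\delta(x)).$$
Here $\bar u$ is the reduction of $u$, and $a_n$ denotes the coefficient of $q^n$. The map $\delta$ is the $q$-expansion of the Cartier–Serre logarithmic differential used in [Ma]. All three maps are compatible with pullback to higher level along $\tau\mapsto\tau$.

**Lemma 2.** *For $x\in J[p]$, $\sigma\in G_p$ and $n\ge1$,*
$$\lambda(\sigma x)=\sigma\lambda(x),\qquad a_n(\delta(x))=\lambda(T_nx),\qquad\lambda(T_px)=\lambda(x)^p.$$

*Proof.* The first formula holds because $G^\sigma$ represents $\sigma x$.

The maps $\mathcal N_\ell$ and $G\mapsto G(q^\ell)$ are endomorphisms of $\mathcal K^\times$ preserving $\mathcal U$. So (1) also holds for $\kappa$. Take logarithmic derivatives in characteristic zero and reduce. This gives
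$$a_n(\delta(T_\ell x))=a_{\ell n}(\delta(x))+\ell\,a_{n/\ell}(\delta(\langle\ell\rangle x)),$$
where the last term is omitted if $\ell\mid M$ or $\ell\nmid n$. The second formula follows by induction on $n$, using the Hecke recursion.

Finally, $\mathcal N_p(u)(q^p)$ reduces to $\bar u(q)^p$. Thus the reduction of $\mathcal N_p(u)$ is obtained by raising the coefficients of $\bar u$ to the $p$-th power. The other factor in (1) is a series in $q^p$ and does not contribute to $\delta$. This gives the third formula. ∎

**Lemma 3.** *Suppose $p\mid M$ and $x\in J[p]^{\rm ord}$. If $\delta(x)=0$, then $\kappa(x)=1$.*

*Proof.* Represent $\kappa(x)$ by $u\in1+q\mathcal O[[q]]$, where $\mu_p\subset\mathcal O$. Since $\theta\bar u=0$, the series $\bar u$ is a $p$-th power. We may therefore assume $u\equiv1\pmod\varpi$.

If $u=1+\varpi^iw$ with $i\ge1$, then
$$\prod_{\zeta^p=1}u(\zeta q)\equiv1+\varpi^i\sum_{\zeta^p=1}w(\zeta q)\equiv1\pmod{\varpi^{i+1}},$$
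because the sum is divisible by $p$. Hence $\mathcal N_p^n(u)\equiv1\pmod{p^2}$ for all large $n$. The binomial series then shows that $\mathcal N_p^n(u)\in\mathcal U^p$.

So $\kappa(T_p^nx)=1$ for all large $n$. As $T_p$ is an automorphism of the finite group $J[p]^{\rm ord}$, we have $T_p^nx=x$ for infinitely many $n$. ∎

## 4. Injectivity

**Proposition 4.** *Let $x\in J[p]$. If $\kappa(\sigma x)=1$ for all $\sigma\in G_{\mathbb Q}$, then $x\in\Sigma$.*

*Proof.* Let $G$ represent $x$. Multiply $G$ by the $p$-th power of a polynomial in $j$, and by a constant. We may then assume that $G$ is holomorphic on the upper half plane and lies in $\mathcal O_F((q))$ for a number field $F$. After enlarging $F$, it has a $p$-th root $y\in F((q))$.

At a finite place $v$ of $F$, write $G=ch^pu$ as in Lemma 1. The $p$-th root of $u$ with constant term 1 lies in $\mathcal O[[q]]$. For $v\nmid p$ this follows from the binomial series. For $v\mid p$ it is the hypothesis, since every place above $p$ is conjugate to the fixed one.

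Thus $y\in\operatorname{Frac}\mathcal O[[q]]$. As $y^p$ lies in the normal ring $\mathcal O((q))$, so does $y$. This holds for every $v$, so $y\in\mathcal O_F((q))$.

All orders of $G$ on $X$ are divisible by $p$. Hence $y$ is a holomorphic function on the upper half plane, meromorphic at the cusps. It satisfies $y\circ\gamma=\chi(\gamma)y$ for a character $\chi:\pm\Gamma_H(M)\to\mu_p$ that kills $-1$ and all parabolic elements.

Apply (F4) to the product of $y$ with a power of the discriminant form. It shows that $\ker\chi$ is a congruence subgroup. This subgroup contains every $\mathrm{SL}_2(\mathbb Z)$-conjugate of $\left(\begin{smallmatrix}1&M\\0&1\end{smallmatrix}\right)$, so it contains $\Gamma(M)$ by Wohlfahrt's theorem [Wo]. It also contains $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, so it contains $\Gamma_1(M)$.

Thus $y$ is a function on $X_1(M)$, and $x\in\Sigma$. ∎

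Define the map of Theorem B by
$$\Phi(\varphi)=\lambda\circ\varphi.$$
It is $k$-linear, where $k$ acts on the target through $V$. By Lemma 2, $\Phi(\varphi)$ is $G_p$-equivariant and $\Phi(T_p\varphi)=\Phi(\varphi)\circ\mathrm{Frob}_p$.

**Proposition 5.** *The map $\Phi$ is injective.*

*Proof.* Suppose $\varphi\ne0$ and $\lambda\circ\varphi=0$. Put $Z=\varphi(V)\cong V$.

Write $n=n'p^i$ with $p\nmid n'$. On $J[p]$ we have $T_n=T_p^iT_{n'}$, and $T_{n'}$ preserves $Z$. For $x\in Z$, Lemma 2 gives
$$a_n(\delta(x))=\lambda(T_{n'}x)^{p^i}=0.$$
So $\delta(Z)=0$.

Suppose $p\mid M$. Since $Z$ is $G_{\mathbb Q}$-stable, Lemma 3 and Proposition 4 give $Z\subset\Sigma$. This is impossible, because $G_{\mathbb Q}$ has non-abelian image on $V$.

Suppose $p\nmid M$. Pullback to $J_1(M)$ is injective on $Z$, so we may assume $J=J_1(M)$. Let $J'$ be as in (F3), and write $U_p$ for its $p$-th Hecke operator. By (1), on $J[p]$ we have
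$$U_pB_1=B_1T_p-B_p\langle p\rangle,\qquad U_pB_p=pB_1=0.\tag{3}$$
The Galois-equivariant map $s=U_pB_1:J[p]\to J'[p]$ is injective by (3) and (F3). It satisfies $U_ps=sT_p$ and $\delta(sx)=U\delta(x)$. So $sZ$ lies in $J'[p]^{\rm ord}$ and is killed by $\delta$. Since $J'$ has the form $J_{H'}(Mp)$, the previous paragraph gives a contradiction. ∎

## 5. Weight one forms modulo 2

In this section $p=2$, $N\ge5$ is odd, and $J=J_1(N)$.

**Proposition 6.** *If $x\in J[2]$ is fixed by $I_2$, there is a Katz form $g_x\in M_1$ with $\theta g_x=\theta\delta(x)$ as $q$-series.*

*Proof.* Let $W$ be the ring of integers of the maximal unramified extension of $\mathbb Q_2$, with Frobenius $\sigma$. Let $\mathcal X/W$ be the smooth proper model of $X_1(N)$, with special fibre $C$.

Let $\mathcal X'/W$ be the Deligne–Rapoport model for $\Gamma_1(N)\cap\Gamma_0(2)$ [DR, V.1 and VI.6]. It is regular. Its special fibre is reduced and consists of two copies $C_\infty,C_0$ of $C$, crossing transversally at the supersingular points.

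Let $\pi_1,\pi_2:\mathcal X'\to\mathcal X$ be the degeneracy maps, given by $q\mapsto q$ and $q\mapsto q^2$. Identify $C_\infty$, the component containing $\infty$, with $C$ by $\pi_1$. Then $\pi_2|_{C_\infty}$ is the $\overline{\mathbb F}_2$-linear Frobenius of $C$.

*Step 1: a logarithm.* Let $G$ be a rational function on $\mathcal X$ that is a unit at the generic point of $C$. Put
$$R(G)=\frac{(\pi_1^*G)^2}{\pi_2^*(G^\sigma)}=\frac{G(q)^2}{G^\sigma(q^2)}.$$
This function restricts to 1 on $C_\infty$, and 2 is a uniformizer at the generic point of $C_\infty$. So we can define
$$\mathcal L(G)=\frac{R(G)-1}{2}\bigg|_{C_\infty}\in\overline{\mathbb F}_2(C).$$
Since $R$ is multiplicative, $\mathcal L(GG')=\mathcal L(G)+\mathcal L(G')$. In particular $\mathcal L$ kills squares.

*Step 2: choice of $G$.* The point $x$ is defined over $W[1/2]$, and the curve has a rational point. So $x$ is the class of a divisor $D$ over $W[1/2]$, and $2D=\operatorname{div}G$ with $G$ defined over $W[1/2]$.

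Scale $G$ by a power of 2 to make it a unit at the generic point of $C$. Its divisor on $\mathcal X$ is then twice the closure of $D$. In $\mathcal K$ we have $G=ch^2u$ with $[u]=\kappa(x)$. We can rescale $h$ to have Gauss norm 1, and then $c$ is a unit. Hence $\delta(x)=\theta\bar G/\bar G$.

*Step 3: poles.* Let $P$ be a closed point of $C$. The local ring $\mathcal O_{\mathcal X,P}$ is factorial, so $G=eb^2$ with $e$ a unit at $P$ and $b$ a rational function. Thus $\mathcal L(G)=\mathcal L(e)$.

The function $e^\sigma$ is a unit at $P^\sigma=\pi_2(P)$. Therefore $R(e)-1$ is regular on $\mathcal X'$ at $P\in C_\infty$, and it vanishes along $C_\infty$.

If $P$ is ordinary or a cusp, then 2 is a local equation for $C_\infty$. So $\mathcal L(e)$ is regular at $P$.

If $P$ is supersingular, choose local equations $t$ for $C_\infty$ and $s$ for $C_0$ with $st=2$. Write $R(e)-1=tw$ with $w$ regular at $P$. Then $\mathcal L(e)=(w/s)|_{C_\infty}$. Since $s$ restricts to a uniformizer on $C_\infty$, this has at most a simple pole at $P$.

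The Hasse invariant has weight $p-1=1$ and vanishes at the supersingular points. Hence
$$g_x=A\cdot\mathcal L(G)\in M_1.$$

*Step 4: the $q$-expansion.* We have
$$\frac{\theta R(G)}{R(G)}=2\,\frac{\theta G}{G}-2\Big(\frac{\theta G}{G}\Big)^{\!\sigma}(q^2).$$
Divide by 2 and reduce. This gives $\theta g_x=\delta(x)-\delta(x)^2$. So $g_x$ and $\delta(x)$ have the same coefficients in odd degrees. In characteristic 2, this says $\theta g_x=\theta\delta(x)$. ∎

**Proof of Theorem A.** By (F5), $\bar\rho$ comes from a weight two newform of level $N$. In particular $N\ge5$. Let $\iota:\mathbb T\to\overline{\mathbb F}_2$ be the resulting homomorphism, with kernel $\mathfrak m$. Put $f=\sum\iota(T_n)q^n\in S_2$.

By (F6), $\mathfrak m$ is ordinary. By (F2), $J[\mathfrak m]$ is a nonzero sum of copies of $V$, so $I_2$ acts trivially on it. By Proposition 5, $\lambda$ does not vanish on $J[\mathfrak m]$.

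Consider the maps $\mathbb T/\mathfrak m\to\overline{\mathbb F}_2$ given by $t\mapsto\lambda(tx)$, for $x\in J[\mathfrak m]$. Their $\overline{\mathbb F}_2$-span is a nonzero $(\mathbb T/\mathfrak m)\otimes\overline{\mathbb F}_2$-submodule of $\operatorname{Hom}_{\mathbb F_2}(\mathbb T/\mathfrak m,\overline{\mathbb F}_2)$. It therefore contains a field embedding. By Lemma 2 it is stable under squaring of values, so it contains every embedding, including $\iota$.

By Lemma 2 again, $f=\sum c_i\delta(x_i)$ for some $x_i\in J[\mathfrak m]$ and $c_i\in\overline{\mathbb F}_2$. Proposition 6 now shows that $\theta f$ lies in the image of
$$M_1\longrightarrow M_5,\qquad g\longmapsto\theta(Ag).$$
This map commutes with the diamond operators and with $T_\ell$ for all odd $\ell$. The form $\theta f=q+\cdots$ is a nonzero eigenvector for these operators, with the same eigenvalues as $f$. That system of eigenvalues therefore occurs in $M_1$.

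Choose an eigenvector for $T_2$ in the corresponding eigenspace. Its Galois representation is $\bar\rho$. It is cuspidal, because non-cuspidal eigenforms have reducible Galois representations. ∎

## 6. Proof of Theorem B

Let $p$ be arbitrary again. Fix an embedding $\iota:k\to\overline{\mathbb F}_p$. Put $\bar\rho=V\otimes_\iota\overline{\mathbb F}_p$, and let $N_0$ be its prime-to-$p$ conductor.

### Doubling at every level

For $\ell\ne p$, put $P_\ell(\bar\rho)=\det(1-Y\,\mathrm{Frob}_\ell\mid\bar\rho_{I_\ell})$. For a normalized eigenform $f$, define its Euler polynomial by $\sum_i a_{\ell^i}(f)Y^i=P_\ell(f)^{-1}$. The next lemma is the standard conductor comparison of Carayol and Livné.

**Lemma 7.** *Let $f\in\mathcal S(M)$ be a normalized eigenform with representation $\bar\rho$. For $\ell\ne p$, we have $P_\ell(\bar\rho)=P_\ell(f)Q_\ell$, where $Q_\ell$ is a polynomial of degree at most $v_\ell(M)-v_\ell(N_0)$. In particular $N_0\mid M$.*

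*Proof.* Lift $f$ to a characteristic zero eigenform $\tilde f$. Then $\tilde f=\sum_{d\mid M/M_0}c_df_0(q^d)$ for a newform $f_0$ of level $M_0\mid M$. Compare the coefficients of $\ell$-power index. This shows that $P_\ell(f_0)/P_\ell(\tilde f)$ is a polynomial of degree at most $v_\ell(M/M_0)$. It is integral, since $P_\ell(\tilde f)$ has constant term 1.

Let $\rho_0$ be the $p$-adic representation of $f_0$. By [Ca], $P_\ell(f_0)=\det(1-Y\,\mathrm{Frob}_\ell\mid(\rho_0)_{I_\ell})$, and the conductor exponent of $\rho_0$ at $\ell$ is $v_\ell(M_0)$.

Take a stable lattice in $\rho_0$. The torsion-free quotient of its $I_\ell$-coinvariants reduces to a quotient of $\bar\rho_{I_\ell}$. So the reduction of $P_\ell(f_0)$ divides $P_\ell(\bar\rho)$, with quotient of degree $\dim\bar\rho_{I_\ell}-\dim(\rho_0)_{I_\ell}$. The Swan conductors of $\rho_0$ and $\bar\rho$ agree, so this degree is $v_\ell(M_0)-v_\ell(N_0)$. ∎

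**Lemma 8.** *Suppose $J=J_1(M)$ and $V$ is unramified at $p$. Then $\dim_k(\mathbb T/\mathfrak n\mathbb T)^{\rm ord}\ge2$.*

*Proof.* By Theorem A for $p=2$, and (F5) for odd $p$, there is a normalized weight one cuspidal eigenform $g$ of level $N_0$ giving $\bar\rho$. We have $N_0\ge5$, since in smaller level the line bundle of weight one cusp forms has negative degree.

By (F7), $g(q)$ and $g(q^p)$ span a plane in $\mathcal S(N_0^*)$. On this plane:

- $T_\ell$ acts as $a_\ell(g)$ for $\ell\ne p$;
- $\ell\langle\ell\rangle=T_\ell^2-T_{\ell^2}$ acts as $\det\bar\rho(\mathrm{Frob}_\ell)$ for $\ell\nmid N_0p$;
- $T_p=U$ acts invertibly, by (2).

Lemma 7, applied at level $N_0^*$ to an eigenform in this plane, gives $P_\ell(g)=P_\ell(\bar\rho)$ for all $\ell\ne p$.

Extend $\iota$ to $\mathbb T/\mathfrak m$. Let $f\in\mathcal S(M)$ be the corresponding eigenform, and let $Q_\ell$ be as in Lemma 7. If $p$ is odd then $p\mid M$, since otherwise $\det\bar\rho$ would be ramified at $p$. So $N_0^*\mid M$ in all cases.

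Define coefficients $c_d$ by the formal identity $\sum_d c_dd^{-s}=\prod_{\ell\ne p}Q_\ell(\ell^{-s})$, and put
$$h=\sum_d c_d\,g(q^d).$$
The degree bound in Lemma 7 shows that only divisors $d$ of $M/N_0^*$ prime to $p$ occur. Hence $h(q)$ and $h(q^p)$ lie in $\mathcal S(M)$. They are independent, because $a_1(h)=1$.

Both have the same diamond character as $f$. The series $h$ has an Euler product whose factor at each $\ell\ne p$ is $Q_\ell/P_\ell(\bar\rho)=P_\ell(f)^{-1}$. So $\mathbb T'$ acts on both series through $\iota$. Also $T_p=U$ acts invertibly on their span, since $U$ commutes with $q\mapsto q^d$ for $p\nmid d$.

By (F1), these series give two independent $\iota$-linear functionals on $(\mathbb T/\mathfrak n\mathbb T)^{\rm ord}$. ∎

### Two further lemmas

Write $\mathbb T_{\mathfrak m}$ for the completion of $\mathbb T$ at $\mathfrak m$. The next lemma does not require $\mathfrak m$ to be ordinary.

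**Lemma 9.** *If $\mu(\mathfrak m)=1$, then $\dim_kJ[\mathfrak n]_{\mathfrak m}=2\dim_k\mathbb T_{\mathfrak m}/\mathfrak n\mathbb T_{\mathfrak m}$.*

*Proof.* By Nakayama's lemma, the Pontryagin dual of $J[p^\infty]_{\mathfrak m}$ is a quotient of $\mathbb T_{\mathfrak m}^2$. By (F1) the two have the same $\mathbb Z_p$-rank, so they are isomorphic. Now reduce modulo $\mathfrak n$. ∎

**Lemma 10.** *If $V$ is unramified at $p$, pullback gives an isomorphism $J_H(M)[\mathfrak n]\to J_1(M)[\mathfrak n]$. On the right, $\mathfrak n$ denotes the inverse image ideal.*

*Proof.* Let $L$ be the maximal abelian extension of $\mathbb Q(\mu_{2p})$. We first show that $G_L$ acts unipotently on the kernel and cokernel of
$$\beta:J_H(M)[p]\to J_1(M)[p]^\Delta.$$
This is clear for the kernel $\Sigma$.

Let $\mathcal P\subset\overline{\mathbb Q}(X)^\times/\overline{\mathbb Q}(X)^{\times p}$ be the preimage of $J_1(M)[p]$. By inflation–restriction, the cokernel of $\mathcal P\to J_1(M)[p]^\Delta$ embeds in $H^2(\Delta,\mu_p)$, on which $G_L$ acts trivially.

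Taking divisors embeds $\mathcal P/J_H(M)[p]$ in $\mathbb F_p^S$. Here $S$ is the set of points of $X$ above which $X_1(M)$ has ramification index divisible by $p$. A point of $S$ is a cusp, or has $j=1728$ with $p=2$, or has $j=0$ with $p=3$. Cusps are defined over cyclotomic fields, and the other points are defined over $L$ by complex multiplication. So $G_L$ acts trivially on $\mathbb F_p^S$, which proves the claim.

Next, $G_L$ does not act unipotently on $V$. If it did, it would act trivially, since it is normal in $G_{\mathbb Q}$. Then $G_{\mathbb Q(\mu_{2p})}$ would have abelian image on $V$. But $\mathbb Q(\mu_{2p})$ is totally ramified at $p$ and $V$ is unramified there. So this image equals the image of $G_{\mathbb Q}$, a contradiction.

By (F2), the kernel and cokernel of $\beta$ have no $\mathfrak n$-torsion. Hence $\beta$ is an isomorphism after localizing at $\mathfrak n$. Finally, $\Delta$ acts trivially on $J_1(M)[\mathfrak n]$, because $\langle d\rangle-1\in\mathfrak n$ for $d\in H$. ∎

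### End of the proof

Let $\Omega$ be the source of $\Phi$. By (F2), $J[\mathfrak n]^{\rm ord}=V\otimes_k\Omega$. This contains $J[\mathfrak m]$, so $\Omega\ne0$.

By Hilbert's Theorem 90, the target of $\Phi$ is an $\mathbb F_p$-form of $\operatorname{Hom}_{\mathbb F_p}(V_{I_p},\overline{\mathbb F}_p)$. So it has $k$-dimension $\dim_kV_{I_p}$, and it separates the points of $V_{I_p}$. Proposition 5 gives
$$1\le\dim_k\Omega\le\dim_kV_{I_p}.$$
If $V$ is ramified at $p$, both dimensions are 1 and $\Phi$ is bijective.

Suppose $V$ is unramified at $p$. We must exclude $\dim_k\Omega=1$, and by Lemma 10 we may take $J=J_1(M)$. Each ordinary maximal ideal $\mathfrak m'$ above $\mathfrak n$ contributes at least $2[\mathbb T/\mathfrak m':k]$ to $\dim_kJ[\mathfrak n]^{\rm ord}$. So if $\dim_k\Omega=1$, then $\mathfrak m$ is the only such ideal and $\mu(\mathfrak m)=1$. Lemmas 9 and 8 then give
$$2=\dim_kJ[\mathfrak n]^{\rm ord}=2\dim_k(\mathbb T/\mathfrak n\mathbb T)^{\rm ord}\ge4,$$
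which is absurd. So $\Phi$ is bijective, and part 1 follows.

For part 2, write $\mathfrak m=(\mathfrak n,P(T_p))$ with $P\in k[Y]$ irreducible. Then
$$\mu(\mathfrak m)=\frac{\dim_k\ker\big(P(T_p)\mid\Omega\big)}{\deg P}.$$
Since $\dim_k\Omega\le2$, this is 1 or 2. It is 2 exactly when $\dim_k\Omega=2$ and $T_p$ is scalar on $\Omega$. Through $\Phi$, this says that $V$ is unramified at $p$ and $\mathrm{Frob}_p$ is scalar.

For part 3, let $\alpha\in k^\times$ be that scalar. Then $\mathbb T/\mathfrak m=k$ and $J[\mathfrak m]=V\otimes_k\Omega$. The copies of $V$ in $J[\mathfrak m]$ correspond to the lines $k\varphi\subset\Omega$. Define the *ordinary line* of the copy $\varphi(V)$ to be $\ker(\delta\circ\varphi)\subset V$. By Lemma 2 and (F1), it is the largest $k$-subspace of $\ker\Phi(\varphi)$.

By Hilbert's Theorem 90, there is a nonzero additive map $\psi:k\to\overline{\mathbb F}_p$ with $\psi(\alpha t)=\psi(t)^p$. The map $\xi\mapsto\psi\circ\xi$ from $\operatorname{Hom}_k(V,k)$ to the target of $\Phi$ is $k$-linear and injective, hence bijective. The largest $k$-subspace of $\ker(\psi\circ\xi)$ is $\ker\xi$. So every line in $V$ is the ordinary line of exactly one copy. ∎

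## 7. Proof of Theorem C

Here $\det V$ is the mod $p$ cyclotomic character. So $V$ can be unramified at $p$ only if $p=2$. In that case a scalar Frobenius has square 1, and is therefore trivial.

Theorem B thus settles the case $T_p\notin\mathfrak m$. The case $T_p\in\mathfrak m$ with $p\nmid N$ is (F6). It remains to treat $N=pN'$ with $p\nmid N'$ and $\mathfrak m=(\mathfrak n,T_p)$. Then $\mathbb T/\mathfrak m=k$.

Consider $B=(B_1,B_p):J_0(N')^2\to J_0(N)$. By (F3), its $p$-torsion kernel lies in $\Sigma^2$, so its kernel has no $\mathfrak n$-torsion. Its cokernel is the $p$-new quotient, on which $T_p^2=1$. Hence $J_0(N)[\mathfrak m]$ lies in the isomorphic image of $J_0(N')[\mathfrak n]^2$.

For $x,x'\in J_0(N')[\mathfrak n]$, formula (3) gives
$$U_p(B_1x+B_px')=B_1T_px-B_px,$$
which vanishes exactly when $x=0$. Therefore
$$J_0(N)[\mathfrak m]\cong J_0(N')[\mathfrak n].$$
From now on, $\mathbb T$ is the Hecke algebra of level $N'$. We have $N'\ge5$, since $J_0(N')\ne0$.

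Suppose $V_{I_p}\ne0$. By (F6), every maximal ideal of $\mathbb T$ above $\mathfrak n$ is ordinary. Part 1 of Theorem B gives $\mu(\mathfrak m)=2$ if $V$ is unramified at $p$, and $\mu(\mathfrak m)=1$ otherwise.

Suppose $V_{I_p}=0$. By Proposition 5, no maximal ideal above $\mathfrak n$ is ordinary. So $\mathbb T/\mathfrak n\mathbb T$ is local and $T_p$ is nilpotent in it. By (F6) and Lemma 9, it suffices to show that $\mathbb T/\mathfrak n\mathbb T=k$.

If not, there is a nonzero $\iota$-linear functional on $\mathbb T/\mathfrak n\mathbb T$ vanishing on $k$. By (F1) it gives a nonzero form $h\in S_2$ of level $N'$. This form satisfies $\theta h=0$ and is killed by a power of $U$.

By (F7), $h=A^rg^p$ for a cusp form $g$, necessarily of positive weight. Comparing weights gives $p=2$, $r=0$ and $g\in S_1$. Thus $h$ lies in the space
$$\{g_1(q)+g_2(q^2):g_1,g_2\in S_1\}.$$
By (2), $U$ maps this finite-dimensional space onto itself, so it is injective there. This contradicts the choice of $h$. ∎
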